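\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\def\R{\mathbb{R}}
\def\bv{\mathbf{v}}
\def\cA{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Pressure estimates and finiteness of ends]{Pressure estimates and finiteness of ends for finite-Morse-index solutions to two-dimensional semilinear equations with general nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded solutions of finite Morse index to $\Delta u=f(u)$ in the plane. For the Allen--Cahn equation with two nondegenerate wells, Wang and Wei proved that such solutions have finitely many ends. We obtain a structure theorem for every nonlinearity whose zeros have finite order, and hence for every real-analytic $f\not\equiv0$. The wells may be degenerate, there may be several of them, and they need not minimize the potential. First, a solution that has a limit at infinity has finite energy. Second, any other solution has finitely many ends, each of finite total curvature and modelled on a one-dimensional layer. Third, the energy grows linearly at a quantized rate, and the directions of the ends are balanced.

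The proof regards $u$ as the stream function of a steady Euler flow and estimates the pressure of that flow. It uses neither Modica's inequality nor a reduction to the Toda system.
\end{abstract}

\maketitle

\section{Introduction}

We consider bounded entire solutions of the semilinear elliptic equation
\begin{equation}\label{eq}
\Delta u=f(u)\quad\text{in }\R^2,
\end{equation}
where $f\in C^1(\R)$. Let $W$ be a primitive of $f$. The second variation of the energy $\int\frac12|\nabla u|^2+W(u)$ is
\[
Q(\varphi)=\int_{\R^2}\big(|\nabla\varphi|^2+f'(u)\varphi^2\big)\,dx.
\]
The Morse index of $u$ is the supremum of the dimensions of the subspaces of $C_c^\infty(\R^2)$ on which $Q$ is negative definite. We call $u$ stable in an open set $\Omega$ if $Q\ge0$ on $C_c^\infty(\Omega)$. A solution of finite Morse index is stable outside a compact set, since otherwise there would be infinitely many negative directions with disjoint supports.

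Our only assumption on $f$ is that its zeros have finite order:
\begin{enumerate}[label=\textup{(H)}]
\item For each zero $a$ of $f$ there is a real number $k\ge1$ such that $|s-a|^{1-k}f'(s)$ has finite nonzero limits as $s\to a^+$ and as $s\to a^-$.
\end{enumerate}
This holds for every real-analytic $f\not\equiv0$, for every $C^1$ function with simple zeros, and for the degenerate potentials $W(s)=|1-s^2|^\mu$ with $\mu\ge2$.

Bounded stable solutions of \eqref{eq} are one-dimensional for every $f$ \cite{AC,BCN,Da,FSV,GG}. Solutions of finite Morse index are much less well understood. Dancer \cite{Da} studied them for generic nonlinearities, and Dupaigne and Farina \cite{DF} showed that they have a limit at infinity when a single constant is the only bounded stable solution. The difficult case occurs when two zeros of $f$ are joined by a layer, that is, by a monotone one-dimensional solution. Transition curves can then extend to infinity, as in the multiple-end solutions of \cite{DKPW}, and the question is whether there can be infinitely many of them.

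For double-well potentials it was long conjectured that finite Morse index implies finitely many ends and linear energy growth; see \cite{Gui12,Wa}. Wang and Wei \cite{WW} proved this when the two wells are nondegenerate absolute minima. Their argument relies on the exponential tails of the layer, which make neighbouring transition curves interact through a Toda system. For the Allen--Cahn equation, results in higher dimensions have been obtained recently in \cite{Hu,LLWWWW,LWWW,LZ}. To our knowledge, the planar problem has remained open in two basic situations. At a degenerate well the tails are algebraic, and the Toda system does not describe the interaction. When the wells are not absolute minima of $W$ on the range of $u$, Modica's inequality \cite{Mo} fails, and so does the monotonicity formula for the energy.

We settle the problem under (H), which covers both situations. Our starting point is the work of Gui, Li, Xie and Xu \cite{GLXX} on steady Euler flows. The pair
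\[
\bv=\nabla^\perp u=(-\partial_2u,\partial_1u),\qquad P=W(u)-\frac12|\nabla u|^2
\]
solves $\Div(\bv\otimes\bv+PI)=0$, $\Div\bv=0$. The key idea of \cite{GLXX} is to work with the pressure $P$. It is conjugate to the flow angle, so that away from stagnation points
\begin{equation}\label{eqP}
\Div\left(\frac{\nabla P}{|\bv|^2}\right)=0,
\end{equation}
and the Dirichlet integral $\int|\nabla P|^2/|\bv|^2$ of this equation is the total curvature of \cite{GXX}. These facts are used in \cite{GLXX} to prove rigidity theorems and the convergence of $P$ at infinity. We use them to show that the pressure is integrable along each transition curve. Since the pressure is the force that bends these curves, they must straighten out.

\subsection{Main results}
Set
\[
m=\liminf_{|x|\to\infty}u(x),\qquad M=\limsup_{|x|\to\infty}u(x),
\]
and normalize the primitive by $W(m)=0$. By Lemma \ref{lem_far} below, a solution that is stable outside a compact set satisfies $P\to0$ at infinity. Moreover, $W\ge0$ on $[m,M]$, and $W$ has finitely many zeros there,
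\[
m=a_0<a_1<\dots<a_n=M.
\]
These are zeros of $f$, and we call them the \emph{wells}. For $1\le i\le n$, let $g_i:\R\to(a_{i-1},a_i)$ be a solution of $g_i'=\sqrt{2W(g_i)}$, and put
\[
\sigma_i=\int_{a_{i-1}}^{a_i}\sqrt{2W(s)}\,ds.
\]

\begin{theorem}\label{thm_main}
Assume \textup{(H)}. Let $u\in C^2(\R^2)\cap L^\infty(\R^2)$ be a solution of \eqref{eq} that has finite Morse index or, more generally, is stable outside a compact set.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $m=M$, then $\int_{\R^2}\big(|\nabla u|^2+|W(u)|\big)\,dx<\infty$.

\item If $m<M$, then for each $1\le i\le n$ there are a positive even integer $N_i$ and unit vectors $\omega_{i,1},\dots,\omega_{i,N_i}$ with the following property. For every $c\in(a_{i-1},a_i)$, the part of $\{u=c\}$ outside a large disk consists of exactly $N_i$ disjoint arcs $\gamma_j:[0,\infty)\to\R^2$, parametrized by arclength. Each arc has finite total curvature, and as $s\to\infty$,
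\[
\gamma_j'(s)\to\omega_{i,j},\qquad
u(\gamma_j(s)+x)\to g_i\big(\pm\omega_{i,j}^\perp\cdot x+g_i^{-1}(c)\big)\ \text{ in }C^2_{\rm loc}(\R^2),
\]
with a sign that depends only on the arc.

\item If $m<M$, then
\[
\lim_{R\to\infty}\frac1R\int_{B_R}\Big(\frac12|\nabla u|^2+|W(u)|\Big)dx=\sum_{i=1}^nN_i\sigma_i,
\qquad \sum_{i=1}^n\sum_{j=1}^{N_i}\sigma_i\,\omega_{i,j}=0.
\]
\end{enumerate}
\end{theorem}

Theorem \ref{thm_main} will be deduced from the following decay estimates. We write $\kappa$ for the curvature of the level curves of $u$.

\begin{theorem}\label{thm_decay}
Let $f$ and $u$ be as in Theorem \ref{thm_main}, and let $0<\delta<\frac13$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $C>0$ such that $P(x)\ge-C|x|^{-1-\delta}$ for all large $|x|$.
\item Let $c\in(m,M)$ with $W(c)>0$. Then $\{u=c\}$ is a regular curve outside a compact set, and there is $C>0$ such that
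\[
\int_\Gamma\big(|P|+|\kappa|\big)\,ds\le C|x_0|^{-\delta}
\]
whenever $|x_0|$ is large and $\Gamma\subset\{u=c\}$ is a simple arc of length at most $|x_0|/8$ starting at $x_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The range of $\delta$ does not depend on the orders of the zeros of $f$. The proofs use \textup{(H)} only at the wells $a_0,\dots,a_n$. They do not cover wells of infinite order or accumulating wells.
\end{remark}

\begin{remark}
We do not assert that the directions $\omega_{i,j}$ are distinct, or that the arcs stay within bounded distance of half-lines. Both properties hold for nondegenerate double wells \cite{Wa,WW}.
\end{remark}

The simplest new case is that of a degenerate double well. For $\mu=2$, the next statement recovers the finiteness theorem of \cite{WW} for the Allen--Cahn equation.

\begin{coro}\label{cor}
Let $W(s)=|1-s^2|^\mu$ with $\mu\ge2$, and let $u$ be a bounded nonconstant solution of $\Delta u=W'(u)$ in $\R^2$ with finite Morse index. Then $\{u=0\}$ has a positive even number $N$ of ends, and
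\[
\lim_{R\to\infty}\frac1R\int_{B_R}\Big(\frac12|\nabla u|^2+W(u)\Big)dx=N\int_{-1}^1\sqrt{2W(s)}\,ds.
\]
\end{coro}

\subsection{Key ingredients of the proofs}
The negative and positive parts of the pressure require different arguments.

\subsubsection{Negative pressure via Caccioppoli estimates}
Where $P$ is negative, the speed is essentially at least $\sqrt{2|P|}$, so \eqref{eqP} is not too degenerate. A Caccioppoli estimate for \eqref{eqP}, in the spirit of \cite{GLXX} but applied to high powers of $P_-$, gives Theorem \ref{thm_decay}(i). This estimate replaces Modica's inequality.

\subsubsection{Positive pressure via stability}
Testing $Q$ with $|\nabla u|$, as Sternberg and Zumbrun did \cite{SZ}, bounds the total curvature. Even with linear energy growth, this only suggests $P=O(1/|x|)$, which is not integrable along a curve. Testing with $\sqrt{2W(u)}$ controls $P$ if $\sqrt W$ is concave. A related feature of the quartic potential underlies the factorization in \cite{LWWW}. At a degenerate well, however, $\sqrt W$ is convex. We instead round off $|\nabla u|$ where it is much smaller than $\sqrt{W(u)}$, and then use \eqref{eqP} to carry the resulting gain across the layers. This yields
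\begin{equation}\label{key}
\int P_+^{3/2}\sqrt{W_+(u)}\,\eta^2\,dx\le C\int\big(|\nabla u|^2+W_+(u)\big)|\nabla\eta|^2\,dx
\end{equation}
for test functions $\eta$ supported far from the origin. What matters is that the exponent $3/2$ is less than $2$.

\subsubsection{Localization via the momentum flux}
The right-hand side of \eqref{key} counts all the layers in the support of $\eta$, and their number is not known in advance. The Euler equations say that $\nabla u\otimes\nabla u+PI$ is the differential of a map into $\R^2$. This map was used by Smyrnelis \cite{Sm} and Wang \cite{Wa}, and it is related to Gui's Hamiltonian identity \cite{Gui08}. We correct it so that it is almost constant on each layer. A cutoff built from the corrected map isolates boundedly many layers, at a cost that can be absorbed. This proves Theorem \ref{thm_decay}(ii). A nodal domain argument, as in \cite{Da,LWWW,WW}, then shows that there are finitely many ends.

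\medskip
Section \ref{sec_pre} contains the basic identities and the description of the far field. The lower and upper estimates for the pressure are proved in Sections \ref{sec_low} and \ref{sec_up}, and they are localized in Section \ref{sec_curv}. Section \ref{sec_ends} completes the proof of Theorem \ref{thm_main}, and Section \ref{sec_ex} contains the proof of Corollary \ref{cor} and two examples.

\section{Preliminaries}\label{sec_pre}

Throughout, $f$ and $u$ are as in Theorem \ref{thm_main}, and $L=\Delta-f'(u)$. By elliptic regularity, $u$ is bounded in $C^{2,\alpha}(\R^2)$ and belongs to $W^{3,q}_{\rm loc}$ for all $q<\infty$. In particular, $P$ is $C^1$ and globally Lipschitz. We fix $R_0$ such that $u$ is stable in
\[
\Omega=\{|x|>R_0\},
\]
and we shall enlarge $R_0$ finitely many times. A \emph{test function} is a Lipschitz function with compact support. Constants may depend on $u$, $f$ and fixed parameters, but not on points or test functions.

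Where $\nabla u\neq0$, we write locally $\nu=\nabla u/|\nabla u|=(\cos\theta,\sin\theta)$. Thus $|\kappa|=|\Div\nu|\le|\nabla\theta|$. The first two identities below are those of \cite{GLXX}.

\begin{lemma}\label{lem_id}
On $\{\nabla u\neq0\}$ we have
\begin{equation}\label{conj}
\nabla P=-|\nabla u|^2\nabla^\perp\theta,
\end{equation}
equation \eqref{eqP} holds weakly, and $|\nabla u|\,L|\nabla u|=|\nabla u|^2|\nabla\theta|^2$ a.e. Moreover, the rows of $\nabla u\otimes\nabla u+PI$ are curl-free in $\R^2$.
\end{lemma}

\begin{proof}
By \eqref{eq}, $\nabla P=(u_1u_{22}-u_2u_{12},\,u_2u_{11}-u_1u_{12})$, where subscripts denote derivatives. Since $|\nabla u|^2\nabla\theta=u_1\nabla u_2-u_2\nabla u_1$, this gives \eqref{conj}, and hence \eqref{eqP}. The third identity is the component along $\nu$ of $L(|\nabla u|\nu)=0$. Finally, the formula for $\nabla P$ gives $\partial_2(u_1^2+P)=\partial_1(u_1u_2)$ and $\partial_1(u_2^2+P)=\partial_2(u_1u_2)$.
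\end{proof}

We use the classification of stable solutions in the following form.

\begin{lemma}[\cite{Da,FSV}]\label{lem_stable}
Let $f\in C^1(\R)$. A bounded solution of \eqref{eq} that is stable in $\R^2$ is either constant or of the form $g(e\cdot x)$, with $|e|=1$ and $g'>0$.
\end{lemma}

A \emph{limit at infinity} of $u$ is a $C^2_{\rm loc}$ limit of translates $u(x_j+\cdot)$ with $|x_j|\to\infty$. Every such sequence of translates has a convergent subsequence, and its limit is stable in $\R^2$. The convergence of $P$ in the next lemma is also a special case of \cite[Theorem 1.1]{GLXX}.

\begin{lemma}\label{lem_far}
We have $P(x)\to0$ as $|x|\to\infty$. On $[m,M]$, the function $W$ is nonnegative and has finitely many zeros $m=a_0<\dots<a_n=M$. They satisfy $f(a_i)=0$ and $f'(a_i)\ge0$. Every limit at infinity is either a well or a layer $g_i(e\cdot x+b)$.
\end{lemma}

\begin{proof}
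By Lemma \ref{lem_stable}, each limit at infinity has constant pressure, and this constant is a critical value of $W$. The accumulation values of $P$ at infinity form an interval, because the exterior of a disk is connected. By Sard's theorem this interval is a single point $P_\infty$.

Connectedness also shows that every $c\in[m,M]$ equals $u_\infty(0)$ for some limit at infinity $u_\infty$. Then
\[
W(c)-P_\infty=\tfrac12|\nabla u_\infty(0)|^2\ge0.
\]
If equality holds, Lemma \ref{lem_stable} gives $u_\infty\equiv c$. Hence $f(c)=0$, and stability gives $f'(c)\ge0$. Equality does hold for $c=m$ and $c=M$, since $m\le u_\infty\le M$. Thus $P_\infty=W(m)=0$. The zeros of $W$ in $[m,M]$ are isolated by (H), so there are finitely many. A nonconstant limit has a profile satisfying $g'=\sqrt{2W(g)}>0$, which is therefore a translate of some $g_i$.
\end{proof}

By (H), we can fix $\eps_0>0$, smaller than a quarter of the distance between any two wells, with the following property. If $a$ is a well of order $k$ and $0<|s-a|\le\eps_0$, then
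\begin{equation}\label{near}
|W(s)|\asymp|s-a|^{k+1},\qquad |f(s)|\asymp|s-a|^k,\qquad |f'(s)|\asymp|s-a|^{k-1},
\end{equation}
and $(s-a)f(s)$ has the sign of $W(s)$. If $k>1$, we also require
\begin{equation}\label{super}
\frac{(s-a)f'(s)}{f(s)}\ge\frac{k+1}2,
\end{equation}
which is possible because the quotient tends to $k$. Let $J=(m-\eps_0,M+\eps_0)$, and enlarge $R_0$ so that $u(\Omega)\subset J$.

The potential may be negative on $J\setminus[m,M]$. The next lemma shows that these values of $u$ contribute little. The test functions are standard for the Lane--Emden equation \cite{Fa}.

\begin{lemma}\label{lem_out}
We have
\[
\int_{\{u\notin[m,M]\}}\big(|\nabla u|^2+|W(u)|\big)\,dx<\infty,
\]
and $W(u(x))\ge-C|x|^{-2}$ for large $|x|$.
\end{lemma}

\begin{proof}
We treat $w=(u-M)_+$; the argument for $(m-u)_+$ is the same. Let $k$ be the order of $M$, and let $\eta$ be a test function in $\Omega$. Multiplying \eqref{eq} by $w\eta^2$ gives
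\begin{equation}\label{cacc}
\int|\nabla(w\eta)|^2+\int wf(u)\eta^2=\int w^2|\nabla\eta|^2.
\end{equation}
If $W>0$ to the right of $M$, then $wf(u)\asymp w^{k+1}$. If $W<0$ there, then $k>1$ because $f'(M)\ge0$, and $-wf(u)\asymp w^{k+1}$. In this case \eqref{super} and \eqref{cacc} give
\[
0\le Q(w\eta)\le\int w^2|\nabla\eta|^2+\frac{k-1}2\int wf(u)\eta^2.
\]
In both cases we obtain
\[
\int\big(|\nabla w|^2+w^{k+1}\big)\eta^2\le C\int w^2|\nabla\eta|^2.
\]
Put $l=k$ if $k>1$ and $l=2$ if $k=1$, so that $w^{l+1}\le Cw^{k+1}$. Let $|x_0|=4R$ be large, and let $\zeta$ be a standard cutoff between $B_R(x_0)$ and $B_{2R}(x_0)$. Taking $\eta=\zeta^{(l+1)/(l-1)}$ and using Young's inequality, we find
\begin{equation}\label{ball}
\int_{B_R(x_0)}\big(|\nabla w|^2+w^{k+1}\big)\le CR^{-4/(l-1)}.
\end{equation}
Each dyadic annulus is covered by boundedly many such balls, so summation proves the first assertion.

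For the second assertion we may assume that $W<0$ to the right of $M$, so that $l=k>1$. The function $\tilde w(y)=R^{2/(k-1)}w(x_0+Ry)$ satisfies $-\Delta\tilde w\le C\tilde w^{k-1}\tilde w$ weakly in $B_1$. By \eqref{ball}, it is bounded in $L^{k+1}(B_1)$. The potential $\tilde w^{k-1}$ is therefore bounded in $L^q(B_1)$ with $q=\frac{k+1}{k-1}>1$. Local boundedness of subsolutions \cite[Theorem 4.1]{HL} gives $\tilde w(0)\le C$. Hence $W(u(x_0))\ge-CR^{-2(k+1)/(k-1)}\ge-CR^{-2}$ if $u(x_0)>M$.
\end{proof}

The last lemma is known (see, e.g., \cite{WW}), and we include its short proof.

\begin{lemma}\label{lem_nodal}
For every unit vector $e$, each connected component of $\{\partial_eu\neq0\}$ meets $B_{R_0+1}$.
\end{lemma}

\begin{proof}
Suppose that a component $D$ does not. The function $\varphi=|\partial_eu|\mathbf 1_D$ is bounded and Lipschitz. Since $L\partial_eu=0$, we have $Q(\varphi\eta)=\int\varphi^2|\nabla\eta|^2$ for every test function $\eta$. With logarithmic cutoffs $\eta_j$, equal to $1$ on $B_j$, we get $Q(\varphi\eta_j)\to0$. The form $Q$ is nonnegative on test functions in $\Omega$, so the Cauchy--Schwarz inequality for $Q$ shows that $L\varphi=0$ weakly in $\Omega$. But $\varphi\ge0$ vanishes on $\Omega\cap B_{R_0+1}$. The strong maximum principle gives $\varphi\equiv0$, a contradiction.
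\end{proof}

\section{Lower bound for the pressure}\label{sec_low}

In this section stability enters only through Lemmas \ref{lem_far} and \ref{lem_out}.

\begin{proof}[Proof of Theorem \ref{thm_decay}\textup{(i)}]
Let $|x_0|=4R$ be large. By Lemma \ref{lem_out}, there is $t_0=CR^{-2}>0$ such that $W(u)\ge-t_0/2$ in $B_{2R}(x_0)$. Put $\Pi=(-P-t_0)_+$. In this ball,
\begin{equation}\label{speed}
|\nabla u|^2=2W(u)-2P\ge2\Pi+t_0\qquad\text{on the support of }\Pi.
\end{equation}
Fix $p\ge2$ and a test function $\eta$ in $B_{2R}(x_0)$, and set $D=\int\Pi^{p-1}|\nabla\eta|^2$. By \eqref{speed}, we may test \eqref{eqP} with $\Pi^{p-1}\eta^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{caccP}
\int\frac{\Pi^{p-2}|\nabla\Pi|^2}{|\nabla u|^2}\eta^2\le4\int\frac{\Pi^p}{|\nabla u|^2}|\nabla\eta|^2\le2D.
\end{equation}
On $\{\Pi>0\}$, \eqref{conj} and \eqref{speed} give $\Pi|\Div\nu|\le|\nabla\Pi|$. Since $u$ is bounded, it follows that
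\begin{align*}
A:=\int\Pi^p|\nabla u|\eta^2&=-\int u\Div(\Pi^p\eta^2\nu)\\
&\le C\int\Pi^{p-1}|\nabla\Pi|\eta^2+C\int\Pi^p|\eta||\nabla\eta|.
\end{align*}
The first integral on the right is at most $C\sqrt{AD}$, by \eqref{caccP} and the boundedness of $\nabla u$. So is the second, because $\Pi\le C|\nabla u|$. Hence $A\le CD$. Using \eqref{speed} once more, and writing $q=p+\frac12$, we obtain
\[
\int\Pi^q\eta^2\le C\int\Pi^{q-3/2}|\nabla\eta|^2.
\]
Take $\eta=\zeta^{2q/3}$, where $\zeta$ is a standard cutoff between $B_R(x_0)$ and $B_{2R}(x_0)$. Young's inequality gives
\[
\int_{B_R(x_0)}\Pi^q\le CR^{2-4q/3}.
\]
Since $\Pi$ is bounded and Lipschitz uniformly in $x_0$, the left-hand side is at least $C^{-1}\Pi(x_0)^{q+2}$. As $q\to\infty$, the quotient $(4q/3-2)/(q+2)$ tends to $4/3$. For a large fixed $q$ we conclude that $-P(x_0)\le t_0+CR^{-1-\delta}$.
\end{proof}

\section{Upper bounds via stability}\label{sec_up}

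This section proves \eqref{key}. On $J$ and $\Omega$, respectively, define
\[
H=\sqrt{2W_+},\qquad h=H(u).
\]
On $\{W>0\}$ we have $HH'=f$ and $HH''=f'-(H')^2$. By \eqref{near}, $H$ is Lipschitz on $J$, and there is $K\ge1$ such that
\begin{equation}\label{H}
HH''\le K(H')^2,\qquad H\le K|H'|
\end{equation}
at all points of $\{W>0\}$ within distance $\eps_0$ of a well. Fix $\lambda=1/(2\sqrt K)\le\frac12$.

On $\{h>0\}$ we make the classical substitution $z=\int^uds/H(s)$, which is defined up to a locally constant function. Put
\[
\varrho=|\nabla z|=\frac{|\nabla u|}{h},\qquad\text{so that}\qquad 2P=h^2(1-\varrho^2).
\]
If $\varrho<\lambda$, then $W(u)\le\frac43P$. Since $P\to0$, we may enlarge $R_0$ so that $u$ is within $\eps_0$ of a well at all such points. Thus \eqref{H} is available wherever $\varrho<\lambda$.

We round off $|\nabla u|$ by setting
\[
F(r)=r+\frac\lambda3\Big(1-\frac r\lambda\Big)_+^3,\qquad
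\phi=\begin{cases}hF(\varrho)&\text{if }h>0,\\ |\nabla u|&\text{if }h=0.\end{cases}
\]
Then $\phi$ is a Lipschitz function of $(|\nabla u|,h)$, and
\begin{equation}\label{phi}
\max\{|\nabla u|,\lambda h/3\}\le\phi\le|\nabla u|+h.
\end{equation}
Finally, let $G=\{h>0,\ \varrho<\lambda/2\}$, and define
\[
\cA=\begin{cases}h^2|\nabla^2z|^2&\text{on }G,\\ |\nabla u|^2|\nabla\theta|^2&\text{on }\{\phi>0\}\setminus G,\\ 0&\text{on }\{\phi=0\}.\end{cases}
\]
Off $G$, this is the density of the total curvature.

\begin{lemma}\label{lem_sz}
For every test function $\eta$ in $\Omega$,
\begin{equation}\label{sz}
\int\cA\,\eta^2\le6\int\phi^2|\nabla\eta|^2.
\end{equation}
Moreover, $|\nabla u||\nabla\theta|\le\sqrt\cA$ wherever $\nabla u\ne0$, and
\begin{equation}\label{onG}
h|\nabla\varrho|\le\sqrt\cA,\qquad h^4\le C\cA\qquad\text{a.e. on }G.
\end{equation}
\end{lemma}

\begin{proof}
On $\{h>0\}$, write $b=H'(u)$ and $d=(HH'')(u)$. Then \eqref{eq} becomes $\Delta z=b(1-\varrho^2)$. Where $\varrho<\lambda$, it follows that
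\begin{equation}\label{bz}
b^2\le4|\nabla^2z|^2,
\end{equation}
since $|\nabla^2z|^2\ge\frac12(\Delta z)^2\ge\frac9{32}b^2$. Together with \eqref{H}, this gives $h^4\le C\cA$ on $G$. The other pointwise bounds follow from $|\nabla^2z|^2=|\nabla\varrho|^2+\varrho^2|\nabla\theta|^2$.

We claim that $\phi\in W^{2,q}_{\rm loc}(\{\phi>0\})$ and
\begin{equation}\label{sub}
\phi L\phi\ge\tfrac16\cA\qquad\text{a.e. on }\{\phi>0\}.
\end{equation}
The set $\{\phi>0\}$ is the union of the open sets $\{|\nabla u|>\lambda h\}$ and $\{h>0\}$. On the first, $\phi=|\nabla u|$, and the claim follows from Lemma \ref{lem_id}.

On the second, $\nabla h=bh\nabla z$ and $Lh=-hd(1-\varrho^2)$. Hence $L(h\xi)=h\cL\xi$ for any function $\xi$, where
\[
\cL=\Delta+2b\nabla z\cdot\nabla-d(1-\varrho^2).
\]
In particular, $\cL\partial_iz=0$. The function $\mathcal F(p)=F(|p|)$ is $C^2$ on $\R^2$, which gives the asserted regularity. By the chain rule,
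\[
\cL F(\varrho)=S-d(1-\varrho^2)(F-\varrho F'),\qquad S=\sum_{i,j,l}\mathcal F_{ij}(\nabla z)\,z_{il}z_{jl}.
\]
If $\varrho\ge\lambda$, then $F=\varrho F'$ and $S=\varrho|\nabla\theta|^2$, so \eqref{sub} holds. If $\varrho=\lambda y$ with $0\le y<1$, then
\[
F''=\frac{2(1-y)}\lambda,\qquad \frac{F'}{\varrho}=\frac{2-y}\lambda,\qquad
0\le F-\varrho F'=\frac\lambda3(1-y)^2(1+2y)\le\frac{\lambda^2}2F''.
\]
The Hessian of $\mathcal F$ has eigenvalues $F''$ and $F'/\varrho$. Therefore
\[
S\ge F''|\nabla^2z|^2,\qquad S\ge\lambda^{-1}\varrho^2|\nabla\theta|^2,
\]
the second inequality being used only where $\varrho>0$. By \eqref{H} and \eqref{bz},
\[
d(1-\varrho^2)(F-\varrho F')\le2K\lambda^2F''|\nabla^2z|^2\le\tfrac12S.
\]
As $F\ge\lambda/3$, we obtain $\phi L\phi=h^2F\cL F\ge\lambda h^2S/6$. Since $F''\ge1/\lambda$ on $G$, this proves \eqref{sub}.

Now multiply $L\phi\ge\cA/(6\phi)$ by $(\phi-\eps)_+\eta^2$, integrate by parts, and let $\eps\to0$. We get
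\[
\frac16\int\cA\eta^2\le-\int\big(\nabla\phi\cdot\nabla(\phi\eta^2)+f'(u)\phi^2\eta^2\big)=\int\phi^2|\nabla\eta|^2-Q(\phi\eta).
\]
Stability gives \eqref{sz}.
\end{proof}

We next cut off the normal $\nu$ near the stagnation points. On $\{\phi>0\}$, define
\[
\psi=\begin{cases}\min\{1,(4\varrho/\lambda-1)_+\}&\text{if }h>0,\\ 1&\text{if }h=0,\end{cases}\qquad X=\psi\nu,
\]
with $X=0$ where $\psi=0$. Both are locally Lipschitz on $\{\phi>0\}$. We have $\psi=1$ off $G$, $\phi\le h$ on $G$, and $\phi\le C|\nabla u|$ on $\{\psi>0\}$. Lemma \ref{lem_sz} therefore gives
\begin{equation}\label{X}
\phi\big(|\nabla\psi|+|\nabla X|\big)\le C\sqrt\cA\qquad\text{a.e. on }\{\phi>0\}.
\end{equation}

\begin{prop}\label{prop_key}
There is $C>0$ such that
\begin{equation}\label{key2}
\int\big(\cA+P_+^{3/2}h\big)\eta^2\le C\int_{\{\phi>0\}}\phi^2|\nabla\eta|^2
\end{equation}
for every bounded function $\eta$ that has compact support in $\Omega$ and is locally Lipschitz on $\{\phi>0\}$.
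\end{prop}

\begin{proof}
Assume first that $\eta$ is Lipschitz, and put
\[
A=\int P_+^{3/2}h\,\eta^2<\infty,\qquad D=\int\big(\cA\eta^2+\phi^2|\nabla\eta|^2\big).
\]
By Lemma \ref{lem_sz}, it suffices to prove $A\le CD$.

On each connected component $I$ of $J\cap\{W>0\}$, define
\[
\chi(s)=s_I-s,\qquad \xi(s)=\int_{\inf I}^s\chi H,
\]
where $s_I\in I$ is chosen so that $\int_I\chi H=0$. Then $\xi\ge0$, and $\xi$ vanishes at both endpoints of $I$. By \eqref{near}, $\xi\le CH$.

Let $\beta$ be a nondecreasing Lipschitz function that vanishes on $(-\infty,\eps]$ for some $\eps>0$ and satisfies $0\le\beta(t)\le t_+^{1/2}$. Put $\hat\beta(t)=\int_0^t\beta$. On $\{P>0\}$ we have $h>0$, $\varrho<1$, $P\le h^2$ and $\phi\asymp h$. On $\{P>0,\ \psi>0\}$ we also have
\begin{equation}\label{good}
\begin{gathered}
\frac{\lambda h}4\le|\nabla u|\le h,\qquad h|\nabla\theta|\le C\sqrt\cA,\\
|\nabla P|\le h\sqrt\cA,\qquad 0\le\frac1\varrho-1\le\frac{CP}{h^2}.
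\end{gathered}
\end{equation}
The function $\beta(P)\xi(u)\psi\eta^2$ is Lipschitz, with compact support in $\{\nabla u\ne0\}$. We use it to test \eqref{eqP}. The term containing $\beta'$ is nonnegative and can be dropped. Since $\nabla\xi(u)=\chi(u)h\nabla u$, we get
\[
\int\frac{\beta(P)\chi(u)}\varrho X\cdot\nabla P\,\eta^2
\le\int\beta(P)\xi(u)|\nabla\theta|\big(|\nabla\psi|\eta^2+2\psi|\eta||\nabla\eta|\big)\le CD.
\]
Here we used $\beta(P)\xi(u)\le Ch^2$, \eqref{X} and \eqref{good}. By the last two bounds in \eqref{good}, replacing $1/\varrho$ by $1$ gives
\begin{equation}\label{step1}
\int\chi(u)\eta^2X\cdot\nabla\hat\beta(P)\le CD+C\int_{\{P>0\}}\frac{P^{3/2}}h\sqrt\cA\,\eta^2.
\end{equation}
Because $\nabla\chi(u)=-\nabla u$, integration by parts turns the left-hand side into
\[
\int\hat\beta(P)\psi|\nabla u|\eta^2-\int\hat\beta(P)\chi(u)\big(\eta^2\Div X+2\eta X\cdot\nabla\eta\big).
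\]
Combining this with \eqref{step1} and \eqref{X}, we obtain
\[
\int\hat\beta(P)\psi|\nabla u|\eta^2\le CD+C\int_{\{P>0\}}\frac{P^{3/2}}h\big(\sqrt\cA\,\eta^2+\phi|\eta||\nabla\eta|\big).
\]
Since $P\le h^2$, we have $P^{3/2}/h\le(P^{3/2}h)^{1/2}$, so the last integral is at most $C\sqrt{AD}$. Letting $\beta$ increase to $t_+^{1/2}$ yields
\[
\int P_+^{3/2}\psi|\nabla u|\eta^2\le C\big(D+\sqrt{AD}\big).
\]
On $\{P>0\}\setminus G$ we have $\psi|\nabla u|\ge\lambda h/2$. On $G$ we have $P^{3/2}h\le h^4\le C\cA$, by \eqref{onG}. Hence $A\le C(D+\sqrt{AD})$, and so $A\le CD$.

For general $\eta$, apply the result to the Lipschitz function $\eta\min\{1,(\phi/\eps-1)_+\}$. The additional term on the right is bounded by a constant times the integral of $|\nabla\phi|^2$ over $\{\eps<\phi<2\eps\}\cap\operatorname{supp}\eta$, which tends to zero with $\eps$. The integrand on the left of \eqref{key2} vanishes on $\{\phi=0\}$, so Fatou's lemma completes the proof.
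\end{proof}

\section{Curvature of the level curves}\label{sec_curv}

Fix $0<\delta<\frac13$. Let $|x_0|=4R$ be large and put $B=B_{2R}(x_0)\subset\Omega$. By Theorem \ref{thm_decay}(i), there is $t=CR^{-1-\delta}\le1/R$ such that $P\ge-t$ in $B$. By Lemma \ref{lem_id}, we can define $Y:B\to\R^2$ by
\begin{equation}\label{Y}
\nabla Y=\nabla u\otimes\nabla u+(P+t)I,\qquad Y(x_0)=0.
\end{equation}
This matrix is nonnegative, and it is bounded independently of $x_0$. For $\Lambda>0$, put
\[
E_\Lambda=\{x\in B_R(x_0):|Y(x)|\le\Lambda\}.
\]

\begin{prop}\label{prop_loc}
For every $\Lambda>0$ there is $C_\Lambda$, independent of $x_0$, such that
\[
\int_{E_\Lambda}|P|\,h^2\,dx\le C_\Lambda R^{-\delta}.
\]
\end{prop}

\begin{proof}
We have $\Div Y=|\nabla u|^2+2(P+t)=2(W(u)+t)$. This dominates both $|\nabla u|^2$ and $h^2$, so $\phi^2\le4\Div Y$ by \eqref{phi}. Each component $Y_i$ is nondecreasing in $x_i$. Integrating first in $x_i$, we find for every $\eps>0$ that
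\begin{equation}\label{count}
\int_B\phi^2e^{-2\eps|Y|}\le4\sum_{i=1}^2\int_Be^{-2\eps|Y_i|}\,\partial_iY_i\le\frac{CR}\eps.
\end{equation}

Let $\Phi(s)=\int_m^sH$. On $B\cap\{\phi>0\}$, define
\[
Z=Y-\Phi(u)X.
\]
Then $|Z-Y|\le C$, and
\[
\nabla Z=\big(|\nabla u|-\psi h\big)|\nabla u|\,\nu\otimes\nu+(P+t)I-\Phi(u)\nabla X,
\]
where the first term is zero if $\nabla u=0$. Off $G$, the coefficient of $\nu\otimes\nu$ is bounded in absolute value by
\[
\big||\nabla u|^2-h^2\big|\le2|P|.
\]
Indeed, this is an equality if $W(u)\ge0$, and if $W(u)<0$ then $|\nabla u|^2\le-2P$. On $G$, the coefficient is bounded by $h^2\le4P$. We now use $|P|\le P_++t$, $P_+^{1/2}\le h$, the boundedness of $\phi$, and \eqref{X}. This gives
\begin{equation}\label{Z}
\phi^2|\nabla Z|^2\le C\big(\cA+P_+^{3/2}h+t^2\phi^2\big).
\end{equation}

Let $\zeta$ be a standard cutoff between $B_R(x_0)$ and $B$. Apply Proposition \ref{prop_key} to $\eta=\zeta e^{-\eps|Z|}$, extended by zero to $\{\phi=0\}$. By \eqref{Z},
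\[
\int\big(\cA+P_+^{3/2}h\big)\eta^2
\le C\eps^2\int\big(\cA+P_+^{3/2}h\big)\eta^2+C\big(R^{-2}+\eps^2t^2\big)\int_B\phi^2e^{-2\eps|Z|}.
\]
The left-hand side is finite by Lemma \ref{lem_sz}. Fix $\eps$, independently of $x_0$, so small that the first term on the right can be absorbed. Then \eqref{count}, together with $t\le1/R$ and $|Z-Y|\le C$, gives
\[
\int_{E_\Lambda}P_+^{3/2}h\le\frac{C_\Lambda}R,\qquad \int_{E_\Lambda}h^2\le C_\Lambda R.
\]
Since $h$ is bounded, H\"older's inequality yields
\begin{align*}
\int_{E_\Lambda}|P|h^2&\le\Big(\int_{E_\Lambda}P_+^{3/2}h^2\Big)^{2/3}\Big(\int_{E_\Lambda}h^2\Big)^{1/3}+t\int_{E_\Lambda}h^2\\
&\le C_\Lambda\big(R^{-1/3}+R^{-\delta}\big).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_decay}\textup{(ii)}]
On $\{u=c\}$ we have $|\nabla u|^2=2W(c)-2P\to2W(c)>0$ at infinity. By the $C^2$ bound on $u$, there are $r_0,c_0\in(0,1)$ such that, for every distant point $y\in\{u=c\}$,
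\[
h\ge c_0\quad\text{and}\quad\nu(y)\cdot\nabla u\ge c_0\qquad\text{in }B_{2r_0}(y).
\]
Hence $\{u=c\}$ is regular far from the origin, and its length in any distant disk of radius $r_0$ is at most $C$. In $B_{r_0}(y)$, equation \eqref{eqP} is uniformly elliptic with a uniformly Lipschitz coefficient. Interior estimates give
\begin{equation}\label{int}
|P(y)|+|\nabla P(y)|\le C\int_{B_{r_0}(y)}|P|\le C\int_{B_{r_0}(y)}|P|h^2.
\end{equation}

Let $\Gamma$ be as in the statement, so that its length is at most $R/2$. Let $\Gamma'$ be the longest initial subarc of $\Gamma$ on which $|Y|\le1$. The $r_0$-neighbourhood of $\Gamma'$ lies in $E_\Lambda$, with $\Lambda$ independent of $x_0$. Integrating \eqref{int} over $\Gamma'$, and using Fubini's theorem and Proposition \ref{prop_loc}, we obtain
\begin{equation}\label{arc}
\int_{\Gamma'}\big(|P|+|\nabla P|\big)\,ds\le C\int_{E_\Lambda}|P|h^2\le CR^{-\delta}.
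\end{equation}
The unit tangent $\tau$ of $\Gamma$ is orthogonal to $\nabla u$, so \eqref{Y} gives $\partial_\tau Y=(P+t)\tau$. Thus $|Y|\le CR^{-\delta}+tR/2<1$ on $\Gamma'$ when $R$ is large. It follows that $\Gamma'=\Gamma$. Finally, $|\kappa|\le|\nabla\theta|\le c_0^{-2}|\nabla P|$ by \eqref{conj}, so \eqref{arc} is the desired estimate.
\end{proof}

\section{Finiteness of ends and energy growth}\label{sec_ends}

Part (i) of Theorem \ref{thm_main} follows from Lemma \ref{lem_out}, because $\nabla u=0$ a.e. on $\{u=m\}$ and $W(m)=0$. In the rest of this section, $m<M$. Fix $c\in(a_{i-1},a_i)$ and $0<\delta<\frac13$. We first show that a distant level curve that is not heading inwards escapes almost along a straight line.

\begin{lemma}\label{lem_escape}
Let $\gamma$ be a maximal arclength parametrization of the regular part of $\{u=c\}$. Suppose that $r=|\gamma(0)|$ is sufficiently large and that $\gamma(0)\cdot\gamma'(0)\ge0$. Then $\gamma$ is defined and injective on $[0,\infty)$, and
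\[
|\gamma(s)|\ge\frac{r+s}2,\qquad\int_0^\infty|\gamma''|\,ds\le Cr^{-\delta}.
\]
\end{lemma}

\begin{proof}
Let $[0,s_*)$ be the maximal interval on which $\gamma$ is defined and $\int_0^s|\gamma''|<1/5$. On this interval $\gamma$ is injective, and
\[
|\gamma(s)|\ge|\gamma(0)+s\gamma'(0)|-\frac s5\ge\frac{r+s}{\sqrt2}-\frac s5\ge\frac{r+s}2.
\]
Define $s_j$ by $r+s_j=(17/16)^jr$, so that $s_{j+1}-s_j\le|\gamma(s_j)|/8$ whenever $s_j<s_*$. Applying Theorem \ref{thm_decay}(ii) on each of these intervals gives
\[
\int_0^{s_*}|\gamma''|\le C\sum_{j\ge0}(r+s_j)^{-\delta}\le Cr^{-\delta}<\frac1{10}.
\]
The curve stays in the region where $\{u=c\}$ is regular. If $s_*$ were finite, it could be continued beyond $s_*$, contradicting maximality.
\end{proof}

\begin{lemma}\label{lem_trans}
The set $\{u=c\}$ is transversal to $\partial B_r$ for all large $r$.
\end{lemma}

\begin{proof}
Otherwise there are points $p_j\in\{u=c\}$, with $|p_j|\to\infty$, at which the level curve is orthogonal to $p_j$. After a rotation and passage to a subsequence, $p_j/|p_j|\to(0,1)$. Apply Lemma \ref{lem_escape} at $p_j$ in both directions. For large $j$, the component of $\{u=c\}$ through $p_j$ is an entire graph $x_2=\varphi_j(x_1)$, with
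\[
|\varphi_j'|\le\tfrac1{10},\qquad\varphi_j(0)\ge\tfrac12|p_j|.
\]
Hence the region above it does not meet $B_{R_0+1}$, and $\partial_2u$ has a strict constant sign on the graph.

Choose two distinct graphs on which this sign is the same. They are disjoint. Since $u=c$ on both, $\partial_2u$ takes the opposite sign at some point of the vertical segment joining them. The component of $\{\partial_2u\ne0\}$ containing that point lies between the two graphs. This contradicts Lemma \ref{lem_nodal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}\textup{(ii)}]
By Lemma \ref{lem_trans}, for large $r$ the set $\{u=c\}\setminus B_r$ is a finite union of disjoint arcs, each meeting every circle $\partial B_\rho$, $\rho\ge r$, exactly once. Their number is even, since $u-c$ changes sign at each intersection. It is positive, since $m<c<M$. By Lemma \ref{lem_escape}, each arc $\gamma$ has finite total curvature. Thus $\gamma'(s)$ converges to a unit vector $\omega$, and so does $\gamma(s)/|\gamma(s)|$. Lemma \ref{lem_far} identifies the limit of $u(\gamma(s)+\cdot)$ as the stated layer.

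It remains to see that the number of arcs and their directions do not depend on $c$. Let $I\subset(a_{i-1},a_i)$ be a nondegenerate compact interval containing $c$. We claim that
\begin{equation}\label{radial}
\nu(x)\cdot\frac{x}{|x|}\to0,\qquad|\nabla u(x)|-H(u(x))\to0\qquad\text{as }|x|\to\infty,\ u(x)\in I.
\end{equation}
The second limit follows from $P\to0$. For the first, take such a sequence $x_j$. Along a subsequence, $u(x_j+\cdot)$ converges to a layer with profile $g_i$. Hence there are $y_j\in\{u=c\}$ with $|x_j-y_j|\le C$ and $\nu(x_j)-\nu(y_j)\to0$. The first limit is already known along $y_j$, and the claim follows.

By \eqref{radial}, on each large circle the set $\{u\in I\}$ is a union of arcs of uniformly bounded length, each mapped monotonically onto $I$ by $u$. So all levels in $I$ have the same number $N_i$ of ends, with the same directions $\omega_{i,j}$, counted with multiplicity.
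\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}\textup{(iii)}]
Let $I\subset(a_{i-1},a_i)$ be a nondegenerate compact interval, and put $C_\rho=\partial B_\rho\cap\{u\in I\}$. We use $u$ as a parameter on each of the $N_i$ arcs of $C_\rho$. By \eqref{radial}, as $\rho\to\infty$,
\begin{equation}\label{flux}
\begin{gathered}
\int_{C_\rho}|\nabla u|^2\,ds\to N_i\int_IH,\qquad\int_{C_\rho}2W(u)\,ds\to N_i\int_IH,\\
\int_{C_\rho}(\bv\otimes\bv+P\,\mathrm{Id})\frac{x}{|x|}\,ds\to\Big(\int_IH\Big)\sum_{j=1}^{N_i}\omega_{i,j}.
\end{gathered}
\end{equation}

We next estimate the energy near the wells. For $s\in[m,M]$, let $a(s)$ be a nearest well and put $d(s)=|s-a(s)|$. For $0<\eps<\eps_0/2$, define
\[
T(s)=\sgn(s-a(s))\min\{d(s),(2\eps-d(s))_+\}
\]
on $[m,M]$, and let $T=0$ elsewhere. Then $T$ is Lipschitz and $Tf\ge0$. By \eqref{near}, $Tf\ge W/C$ on $\{d\le\eps\}$, with $C$ independent of $\eps$. Multiply \eqref{eq} by $T(u)\eta^2$, where $\eta$ is a standard cutoff between $B_R$ and $B_{2R}$. Since $\int|\nabla\eta|^2\le C$, we get
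\[
\int\big(T'(u)|\nabla u|^2+T(u)f(u)\big)\eta^2\le\frac12\int_{\{T(u)\ne0\}}|\nabla u|^2\eta^2+C.
\]
Here $T'=1$ on $\{0<d<\eps\}$ and $T'=-1$ on $\{\eps<d<2\eps\}$. Therefore, with both integrals restricted to $\{u\in[m,M]\}$,
\[
\int_{B_R\cap\{d(u)<\eps\}}\big(|\nabla u|^2+W(u)\big)\le C\int_{B_{2R}\cap\{\eps\le d(u)\le2\eps\}}|\nabla u|^2+C.
\]
By \eqref{flux}, the right-hand side is at most $C\eps R$ for large $R$, with $C$ independent of $\eps$. The set $\{u\notin[m,M]\}$ carries finite energy by Lemma \ref{lem_out}.

Now apply \eqref{flux} with $I=[a_{i-1}+\eps,a_i-\eps]$, average over $\rho\in(0,R)$, and sum over $i$. Letting $R\to\infty$ and then $\eps\to0$ gives the energy limit. The tensor $\bv\otimes\bv+P\,\mathrm{Id}$ is divergence-free, so its flux through each circle is zero. It is also bounded by $C(|\nabla u|^2+|W(u)|)$. The same passage to the limit therefore gives $\sum_{i,j}\sigma_i\omega_{i,j}=0$.
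\end{proof}

\section{Consequences and examples}\label{sec_ex}

\begin{proof}[Proof of Corollary \ref{cor}]
The zeros of $f=W'$ are $0$ and $\pm1$, and $f'(0)<0$. By Lemma \ref{lem_far}, we have $m,M\in\{-1,1\}$, so the given $W$ is correctly normalized. Suppose that $m=M$. The tensor $\bv\otimes\bv+PI$ is divergence-free and has trace $2W(u)$. This gives the Pohozaev identity
\[
\int_{B_\rho}2W(u)\,dx=\rho\int_{\partial B_\rho}\Big(P+\Big(\bv\cdot\frac x{|x|}\Big)^2\Big)ds.
\]
By Theorem \ref{thm_main}(i), the right-hand side tends to zero along a sequence $\rho_j\to\infty$. Then $W(u)\equiv0$ and $u$ is constant, which is excluded. Hence $m=-1$, $M=1$ and $n=1$, and parts (ii) and (iii) of Theorem \ref{thm_main} apply.
\end{proof}

\begin{example}[Wells that are not absolute minima]
Let $W(s)=(1-s^2)^2(4-s^2)$. All zeros of $f=W'$ are simple. The layer joining $-1$ to $1$ is a solution with $m<M$. Since $W(s)<0$ for $s>2$, the same equation has a radial solution $u>1$ that tends to $1$ at infinity \cite{BGK}. It is stable outside a compact set, because $f'(1)>0$. Its pressure satisfies $P'(r)=u'(r)^2/r$, and is therefore negative everywhere. Thus both alternatives of Theorem \ref{thm_main} occur for a single $f$, and Theorem \ref{thm_decay}(i) cannot be improved to Modica's inequality $P\ge0$.
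\end{example}

\begin{example}[Nonradial solutions of finite energy]
For $f(s)=s-s^3$, Musso, Pacard and Wei \cite{MPW} constructed nonradial sign-changing solutions in $\R^2$ that tend to zero at infinity. They are stable outside a compact set, since $f'(0)=1$. Radial symmetry therefore cannot be added to the conclusion of Theorem \ref{thm_main}(i).
\end{example}

\end{document}
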